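\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\A}{{\mathcal A}}
\DeclareMathOperator{\age}{Age}

\title[Two constants]{Two constants, words and labelled well-quasi-order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study hereditary classes of finite binary structures, such as graphs, posets and tournaments, which stay well-quasi-ordered when a few points are named. We prove that a class which is well-quasi-ordered with two constants is well-quasi-ordered with labels from any well-quasi-order. This settles a conjecture of Oudrar, Pouzet and Zaguia. It also strengthens the recent solution of Pouzet's conjecture for graphs, due to Dumas and Lopez and to Duron, M\"ahlmann and Toru\'nczyk, whose hypothesis concerns arbitrary subsets instead of pairs of points.

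For permutations a single extra point is enough: a permutation class is labelled well-quasi-ordered if and only if its one-point extensions are well-quasi-ordered. This answers a question of Brignall and Vatter.

The number two cannot be lowered, even for the consequences of the theorem. Irrational rotations give $2^{\aleph_0}$ ages of graphs which are well-quasi-ordered with one constant and have unbounded clique-width.
\end{abstract}

\maketitle

\section{Introduction and presentation of the results}

A hereditary class of finite graphs may be well-quasi-ordered by embeddability and cease to be so when its members are labelled. The age of the infinite path is the simplest example: once their two ends are named, the finite paths form an antichain. The classes which withstand every labelling by a well-quasi-order are called \emph{hereditarily}, or \emph{labelled}, \emph{well-quasi-ordered}. How much labelling is needed to reveal that a class is not of this kind?

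A conjecture going back to Pouzet \cite{pouzet72} says that two labels suffice. For graphs it was proved in 2026. Dumas and Lopez \cite{DL} treated the classes of bounded clique-width. Duron, M\"ahlmann and Toru\'nczyk \cite{DMT} then showed that a hereditary class which is well-quasi-ordered with two labels has bounded clique-width, as Daligault, Rao and Thomass\'e \cite{DRT} had predicted.

With two labels one can still distinguish an arbitrary subset of each graph. Oudrar, Pouzet and Zaguia \cite{OPZ} conjectured that it suffices to distinguish two \emph{vertices}, as for paths. The question is asked for all relational structures in Problem 3 of \cite{PZ}. A positive answer was known for minimal prime ages of graphs \cite{OPZ}, and for posets of width two and the associated graphs and bichains \cite{PZ}.

We prove this conjecture for all binary structures with a finite signature (Theorem \ref{thm:main}). Hence a hereditary class of graphs which is well-quasi-ordered with two constants has finitely many bounds and bounded clique-width (Corollary \ref{cor:main}). With one constant both conclusions fail for $2^{\aleph_0}$ ages (Theorem \ref{thm:one}). Without constants, an example of unbounded clique-width was given by Lozin, Razgon and Zamaraev \cite{LRZ}.

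For bichains, that is permutations, we obtain more. Brignall and Vatter showed that the one-point extensions of a labelled well-quasi-ordered permutation class are labelled well-quasi-ordered, and they asked whether the mere well-quasi-ordering of such extensions forces the labelled property (\cite{BV}, Section 4). We prove that it does (Theorem \ref{thm:bichains}). This is not a consequence of the two-label theorem. A new vertex of a graph can encode any subset, whereas a new point of a bichain only cuts each order once.

The proofs isolate two obstructions. The first is a structure associated to a uniformly recurrent word, which generalizes the graphs $G_\mu$ of \cite{OPZ}. The second is a version of the patterns of \cite{BC, DMT}. The fact that there is no other obstruction (Theorem \ref{thm:criterion}) is close, for graphs, to what the methods of \cite{DL, DMT} give. We include a full proof for binary structures. The main point of the paper is to obtain antichains from these obstructions without using labels.

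\section{Organisation of the paper}

Section \ref{sec:prereq} fixes the notation. The results are stated in Section \ref{sec:results}. The two obstructions are studied in Sections \ref{sec:words} and \ref{sec:bands}. Theorem \ref{thm:criterion} is proved in Section \ref{sec:criterion}. Theorems \ref{thm:main}, \ref{thm:bichains} and \ref{thm:one} are proved in Sections \ref{sec:main}, \ref{sec:bichains} and \ref{sec:one} respectively.

\section{Prerequisites}\label{sec:prereq}

\subsection{Binary structures}
A \emph{binary structure} $R$ is a set $V$ equipped with unary and binary relations. The signature is finite and fixed. We write $R_{\restriction X}$ for the structure induced on $X\subseteq V$, and $\age(R)$ for the class of finite structures which embed into $R$. A class $\C$ of finite structures is \emph{hereditary} if it is closed under isomorphism and restriction. A \emph{$\C$-structure} is a structure, finite or not, whose age is included in $\C$. An ultraproduct of $\C$-structures is a $\C$-structure.

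The \emph{value} $\tau(x,y)$ of an ordered pair of points is the isomorphism type of $(R_{\restriction\{x,y\}},x,y)$. Values belong to a finite set $\Lambda$, the value $\tau(x,y)$ determines $\tau(y,x)$, and the embeddings are the maps which preserve values. A point $z\notin\{x,y\}$ \emph{separates} $x$ and $y$ if $\tau(x,z)\neq\tau(y,z)$. The \emph{type} of $x$ over a set $Y$ is the map $y\mapsto \tau(x,y)$ defined on $Y$.

The \emph{complexity} of a partition $(X,Y)$ of $V$ is the least $r$ such that the points of each side have at most $r$ types over the other side. If one side has $r$ types, the other has at most $|\Lambda|^r$.

A \emph{decomposition} of a finite nonempty set is a rooted binary tree of nonempty subsets. The root is the whole set, each internal node is partitioned by its two children, and the leaves are singletons. A finite structure has \emph{width} at most $r$ if its domain $V$ has a decomposition in which the points of each node $Z$ have at most $r$ types over $V\setminus Z$. A $0$-$1$ matrix of rank $\rho$ over the two-element field has between $\rho$ and $2^\rho$ distinct rows. So for graphs bounded width amounts to bounded rank-width, that is, to bounded clique-width \cite{OS}.

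\subsection{Well-quasi-order}
A sequence $(x_n)_{n\in\NN}$ in a quasi-order is \emph{bad} if $x_n\not\leq x_m$ whenever $n<m$. A quasi-order without bad sequences is a \emph{well-quasi-order} (w.q.o.). In a w.q.o., every infinite sequence has an infinite increasing subsequence, and every decreasing sequence of initial segments is eventually constant. Finite unions, finite products and order-preserving images of w.q.o.'s are w.q.o.

We use Higman's theorem \cite{higman}: the finite sequences over a w.q.o., compared by domination of subsequences, form a w.q.o. We also use the minimal bad sequence argument of Nash-Williams \cite{NW} in the following form. If a class of finite labelled structures is closed under restriction and is not w.q.o., then it contains a bad sequence such that the proper restrictions of its terms form a w.q.o.

\subsection{Labels and constants}
Let $Q$ be a quasi-order. Structures whose points are labelled in $Q$ are compared by embeddings which send each point to a point with a greater or equal label. A class $\C$ is \emph{hereditarily w.q.o.} if its members labelled in $Q$ form a w.q.o. for every w.q.o. $Q$. It is \emph{$2$-w.q.o.} if this holds for the two-element antichain. It is \emph{$n^-$-w.q.o.} if the structures $(R,a_1,\dots,a_n)$, where $R\in\C$ and the $a_i$ are points of $R$, form a w.q.o. under embeddings preserving the constants.

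A hereditary class which is hereditarily w.q.o. has finitely many \emph{bounds}, that is, minimal nonmembers \cite{pouzet72}.

\subsection{Words}
A word $\mu$ on $\ZZ$ over a finite alphabet is \emph{uniformly recurrent} if each of its finite factors occurs in all its sufficiently long factors. It is classical that an infinite set of finite words which is closed under factors contains all the finite factors of some uniformly recurrent word on $\ZZ$.

\section{Hereditary classes with constants}\label{sec:results}

\subsection{Two constants}
Here is the main result.

\begin{theorem}\label{thm:main}
For a hereditary class $\C$ of finite binary structures, the following properties are equivalent.
\begin{enumerate}[$(i)$]
\item $\C$ is hereditarily w.q.o.;
\item $\C$ is $2$-w.q.o.;
\item $\C$ is $2^-$-w.q.o.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
A hereditary class of finite binary structures which is $2^-$-w.q.o. has bounded width and finitely many bounds. In a given signature there are only countably many such classes.
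\end{corollary}

\subsection{Bichains}
A \emph{bichain} is a set with two linear orders $<_1$ and $<_2$. Hereditary classes of finite bichains are the same as permutation classes. If $\C$ is such a class, $\C^{+1}$ denotes the class of bichains which fall into $\C$ after the deletion of at most one point.

\begin{theorem}\label{thm:bichains}
For a hereditary class $\C$ of finite bichains, the following properties are equivalent.
\begin{enumerate}[$(i)$]
\item $\C$ is hereditarily w.q.o.;
\item $\C^{+1}$ is w.q.o.;
\item The structures $(B,I_1,I_2)$, where $B\in\C$ and the unary relation $I_h$ is an initial segment of $<_h$ for $h=1,2$, form a w.q.o.
\end{enumerate}
\end{theorem}

\subsection{One constant}
For an irrational $\theta\in(0,1/3)$, let $G_\theta$ be the graph on the circle $\mathbb R/\ZZ$ in which two distinct points are adjacent if their distance is less than $\theta$.

\begin{theorem}\label{thm:one}
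The ages of the graphs $G_\theta$ are pairwise distinct, are $1^-$-w.q.o. and have unbounded clique-width. All but countably many of them have infinitely many bounds.
\end{theorem}

\subsection{Rules and bands}
Theorems \ref{thm:main} and \ref{thm:bichains} go through the same criterion, which needs two definitions.

\begin{definition}
A \emph{$k$-rule} on a structure is a colouring $c$ of its points by a set $\Gamma$ of at most $k$ colours, together with a map $F:\Gamma^2\to\Lambda$. An \emph{arc} of the rule is a pair $(x,y)$ of distinct points such that $\tau(x,y)\neq F(c(x),c(y))$.

A hereditary class $\C$ \emph{has short paths} if for every $k$ there is $d(k)\geq 1$ with the following property. For every $k$-rule on a member of $\C$, if some directed path goes from $x$ to $y$, then one of length at most $d(k)$ does.
\end{definition}

Since paths are finite, the same bound holds in every $\C$-structure.

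\begin{definition}
Let $K$ be an interval of $\NN$. Consider a structure on $K\times\QQ$ in which the value of $((i,s),(j,t))$ depends only on $i$, $j$ and on whether $s<t$, $s=t$ or $s>t$. Denote these three values by $\tau_<(i,j)$, $\tau_=(i,j)$ and $\tau_>(i,j)$. Two distinct indices $i,j$ are \emph{linked} if the three values are not all equal. The structure is a \emph{band} if $i$ and $j$ are linked exactly when $|i-j|=1$.
\end{definition}

The sets $\{i\}\times\QQ$ are the \emph{columns} of the band and the sets $K\times\{s\}$ are its \emph{rows}. The band is \emph{infinite} if $K=\NN$. For each $n$ there are finitely many bands with $K=\{0,\dots,n\}$. By K\H{o}nig's lemma, if bands with arbitrarily many columns are $\C$-structures, then so is some infinite band.

\begin{theorem}\label{thm:criterion}
Let $\C$ be a hereditary class of finite binary structures. If $\C$ has short paths and no infinite band is a $\C$-structure, then $\C$ has bounded width and is hereditarily w.q.o.
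\end{theorem}

An example of Brignall \cite{brignall} shows that the hypothesis on bands alone does not give the second conclusion.

\section{Structures associated to uniformly recurrent words}\label{sec:words}

\begin{lemma}\label{lem:word}
If a hereditary class $\C$ does not have short paths, there are a $\C$-structure $R_\mu$ on $\ZZ$ and a rule $(c,F)$ on it such that:
\begin{enumerate}[$(1)$]
\item for $i<j$, the pair $(i,j)$ is an arc if and only if $j=i+1$;
\item the word $\mu$ given by $\mu(i):=(c(i),\tau(i,i+1))$ is uniformly recurrent.
\end{enumerate}
\end{lemma}

\begin{proof}
For some $k$, the $k$-rules on members of $\C$ have arbitrarily long shortest paths $v_0,\dots,v_n$. We may suppose that $\Gamma$ and $F$ are always the same. For $j\geq i+2$ we have $\tau(v_i,v_j)=F(c(v_i),c(v_j))$. So the word $(c(v_i),\tau(v_i,v_{i+1}))_{i<n}$ determines the structure induced on $\{v_0,\dots,v_{n-1}\}$. Choose a uniformly recurrent word $\mu$ all of whose finite factors are factors of such words. It determines the required structure.
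\end{proof}

The graphs $G_\mu$ of \cite{OPZ}, for $\mu$ a uniformly recurrent $0$-$1$ word on $\ZZ$, are structures of this kind with two colours.

The \emph{runs} of a finite subset of $\ZZ$ are its maximal intervals. By $(1)$, the structure induced by $R_\mu$ on a finite set is determined by the sequence of the words carried by its runs.

A finite interval $Y$ is \emph{rigid} if there are a finite interval $J\supseteq Y$ and an integer $D$ such that every embedding of ${R_\mu}_{\restriction J}$ into $R_\mu$ maps $Y$ onto a set of diameter at most $D$. We say that $(J,D)$ is a \emph{witness} for $Y$. These embeddings are not required to preserve colours.

\begin{lemma}\label{lem:rigid}
There are arbitrarily long rigid intervals.
\end{lemma}

\begin{proof}
Suppose that no interval with more than $K$ elements is rigid. Take a member of $\age(R_\mu)$ with $m$ points. Among its copies in $R_\mu$, choose a copy $X$ with the largest number of runs. We claim that each run of $X$ has at most $K$ elements.

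Suppose that a run $Y$ is longer. For each other run $Z$, use recurrence to choose $3m+1$ intervals carrying the same word as $Z$. We do this so that $Y$ and all these intervals are pairwise at distance at least $2$, and so that the families lie, with respect to $Y$ and to one another, in the same order as the runs. Then $Y$ together with any one interval from each family is a copy of $X$.

Let $J$ be an interval containing $Y$ and all the families. As $Y$ is not rigid, some embedding $f$ of ${R_\mu}_{\restriction J}$ into $R_\mu$ maps $Y$ onto a set of diameter at least $m$. This set is not an interval. Now select one interval in each family in turn, in such a way that its image is at distance at least $2$ from $f(Y)$ and from the images already selected. This is possible: at most $3m$ integers are forbidden, and each of them excludes at most one interval. The image of the resulting copy has more runs than $X$. This contradiction proves the claim.

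A labelled member of $\age(R_\mu)$ is therefore coded by a finite sequence of labelled words of length at most $K$. By Higman's theorem, $\age(R_\mu)$ is hereditarily w.q.o. Now label the points of $[0,n]$ by their colours, and add two distinct marks on $0$ and $n$. A label-preserving embedding of $[0,n]$ into $[0,n']$ preserves arcs, so it gives a directed path of length $n$ from $0$ to $n'$. By $(1)$ this is impossible when $n<n'$. We have obtained a bad sequence, a contradiction.
\end{proof}

\section{Embeddings between bands}\label{sec:bands}

A \emph{marked band of length $n$} is a band on $\{0,\dots,n\}\times\QQ$ with one additional unary relation, the union of the columns $0$ and $n$.

The next lemma refines an argument of \cite{DMT}. There the lengths can be chosen, and a parity condition prevents an embedding from sending both ends to the same end. We shall have no control over the lengths, so these foldings have to be analysed.

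\begin{lemma}\label{lem:marked}
Let $E$ be an infinite set of positive integers and, for $n\in E$, let $B_n$ be a marked band of length $n$. Then $\bigcup_{n\in E}\age(B_n)$ is not w.q.o.
\end{lemma}

\begin{proof}
Let $T_n$ be the restriction of $B_n$ to $N(n)$ rows, where $N(n)$ is large enough for the application of Ramsey's theorem below. We show that, for each $m\in E$, there are at most two values $n<m$ such that $T_n$ embeds into $B_m$. The sequence $(T_n)$ then has no infinite increasing subsequence.

Let $f$ be such an embedding and write $f(i,s)=(\varphi_i(s),\rho_i(s))$. Colour each pair $s<t$ of rows of $T_n$ with the following data:
\begin{itemize}
\item for each $i$, the integer $\varphi_i(s)$ if it is within distance $n$ of $\{0,m\}$, and a special symbol otherwise;
\item for all $i,j$, the way $\rho_i(s)$ compares with $\rho_j(s)$ and with $\rho_j(t)$.
\end{itemize}
The number of colours is bounded in terms of $n$. Take four rows forming a homogeneous set and keep only the first three, $s_1<s_2<s_3$.

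\emph{Columns go to columns.} Since $f$ preserves the mark, $\varphi_0$ is constant with value $0$ or $m$. We treat the value $0$ and show that $n$ is then determined by $B_m$; the other case is symmetric. Suppose that $\varphi_i$ is constant and at most $i$, where $i<n$. The point $(i+1,s_2)$ separates two of the three points of column $i$. Its image therefore lies in column $\varphi_i$ or in an adjacent column. By homogeneity, $\varphi_{i+1}$ is constant and at most $i+1$. Thus all the $\varphi_i$ are constant. Since $\varphi_n\leq n<m$ and column $n$ is marked, $\varphi_n=0$.

\emph{Rows keep their order.} Each $\rho_i$ is injective, hence strictly monotone. Reversing the order of $\QQ$ in $B_m$ if necessary, we suppose that $\rho_0$ increases. Write $i\rhd j$ if $\rho_i(s)<\rho_j(t)$ whenever $s<t$. This relation is transitive, by homogeneity.

Suppose that $i\rhd i$ and $i<n$. The separation used above gives
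\[\rho_i(s_1)\leq\rho_{i+1}(s_2)\leq\rho_i(s_3).\]
By homogeneity, an equality would contradict the injectivity of $\rho_{i+1}$. So $i\rhd i+1\rhd i$, and hence $i+1\rhd i+1$. It follows that $i\rhd j$ for all $i,j$.

Call a set $\{a,b\}$ of one or two column indices of $B_m$ \emph{oriented} if $\tau_<(a,b)\neq\tau_>(a,b)$. This implies $|a-b|\leq1$, and it does not depend on the direction of $\QQ$. Put $r_i:=\rho_i(s_2)$. The points $w_i:=(\varphi_i,r_i)$ are distinct. Since $i\rhd j$ and $j\rhd i$, we obtain for $i\neq j$:
\begin{equation}\label{eq:link}
|i-j|=1\iff \{\varphi_i,\varphi_j\}\text{ is oriented, or } r_i=r_j \text{ and } |\varphi_i-\varphi_j|=1 .
\end{equation}

\emph{The length is determined.} Let $a$ be the least integer such that $\{a\}$ or $\{a,a+1\}$ is oriented, with $a=\infty$ if there is none. No oriented set contains an integer less than $a$. By \eqref{eq:link} and the distinctness of the $w_i$, induction gives $w_i=(i,r_0)$ for $i\leq\min(a,n)$. As $\varphi_n=0$, we get $a<n$. In the same way $w_{n-i}=(i,r_n)$ for $i\leq a$. Since $r_0\neq r_n$, it follows that $a<n-a$.

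If $\{a\}$ is oriented, \eqref{eq:link} applied to $a$ and $n-a$ gives $n=2a+1$. Otherwise $\{a,a+1\}$ is oriented. By \eqref{eq:link} we have $\varphi_{a+1}\neq a$, and $\varphi_{a+1}=a-1$ would give $w_{a+1}=w_{a-1}$. So $\varphi_{a+1}=a+1$. Then $a+1\neq n-a$, and \eqref{eq:link} applied to these two indices gives $n=2a+2$.
\end{proof}

In an infinite band, let $H(i,j)$ be the common value of the pairs going from column $i$ to column $j$, for $|i-j|\geq2$. Two columns $p$ and $q$ are \emph{asymptotic} if $H(p,j)=H(q,j)$ for all large $j$. This is an equivalence relation.

\begin{lemma}\label{lem:asymptotic}
If $\C$ has short paths, an infinite band which is a $\C$-structure has infinitely many classes of asymptotic columns.
\end{lemma}

\begin{proof}
Suppose that $p_1,\dots,p_r$ represent all the classes. Give every point of column $j$ the colour $(\alpha,u)$, where $p_\alpha$ is asymptotic to $j$ and $u:=(H(p_\beta,j))_{\beta\leq r}$. Undefined entries are filled arbitrarily. Put $F((\alpha,u),(\alpha',u')):=u'_\alpha$.

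For this rule, the arcs which start in a given column end in finitely many columns. Since $\C$ has short paths, only finitely many columns can be reached from a given point. But a point of column $j$ does not have the same value with all points of column $j+1$, and these points have the same colour. So an arc leads from it to column $j+1$. This is a contradiction.
\end{proof}

\section{A proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

Throughout this section $\C$ has short paths.

\subsection{Links in an ultrapower}
The following construction is that of a coheir sequence, a basic tool in the theory of monadic dependence (see \cite{BL}).

Let $M$ be a $\C$-structure and $\U$ be an ultrafilter on a set $I$. The elements of the ultrapower $M^{\U}$ are represented by families $a=(a_i)_{i\in I}$, and we regard $M$ as a substructure of $M^{\U}$. Taking limits along $\U$, set
\[
\tau_=(a,b):=\tau(a,b),\qquad
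\tau_<(a,b):=\lim_i\lim_j\tau(a_i,b_j),\qquad
\tau_>(a,b):=\lim_j\lim_i\tau(a_i,b_j).
\]
The \emph{link graph} has vertex set $M^{\U}\setminus M$. Two distinct vertices are adjacent, or \emph{linked}, if these three values are not all equal. We need two facts.

\begin{enumerate}[(U1)]
\item The value $\tau_>(a,b)=\lim_j\tau(a,b_j)$ depends only on $b$ and on the type of $a$ over $M$.
\item There is a $\C$-structure on $M\cup((M^{\U}\setminus M)\times\QQ)$, extending $M$, in which $(a,s)$ has the same type over $M$ as $a$, and $((a,s),(b,t))$ has value $\tau_<(a,b)$, $\tau_=(a,b)$ or $\tau_>(a,b)$ according to whether $s<t$, $s=t$ or $s>t$.
\end{enumerate}

To see (U2), consider a finite part involving the rationals $s_1<\dots<s_n$. We embed it into $M$ by sending $(a,s_h)$ to $a_{i_h}$. The indices $i_h$ are chosen in turn. For the finitely many $a,b$ involved, we require that $a_{i_h}$ has the same type as $a$ over the points of $M$ already in use, that $\tau(a_{i_h},b_{i_h})=\tau_=(a,b)$, and that $\tau(a_{i_h},b)=\tau_<(a,b)$. Each requirement holds on a member of $\U$.

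\begin{lemma}\label{lem:ball}
The vertices of a ball of finite radius in the link graph have finitely many types over $M$.
\end{lemma}

\begin{proof}
Let $\ell\geq1$ be the least radius of a ball with infinitely many types, and let $x$ be its centre. Choose paths $x,a^n_1,\dots,a^n_\ell$, for $n\in\NN$, whose last vertices have distinct types. By minimality of $\ell$, no vertex other than $x$ lies on infinitely many of them. So we may suppose that they meet only in $x$.

We may also suppose that there are points $z^n\in M$ with
\begin{equation}\label{eq:z}
\tau(a_\ell^n,z^n)\neq\tau(a_\ell^{n'},z^n)\quad\text{for } n<n'.
\end{equation}
Indeed, at each step take a point of $M$ on which the remaining types do not all agree. Keep infinitely many paths whose types agree there, and select a path whose type differs from theirs at this point.

By Ramsey's theorem, we may further suppose that all the values $\tau_<,\tau_=,\tau_>$ between the elements $x,a^n_h,z^n$ depend on the superscripts only through their relative order. By \eqref{eq:z}, the $z^n$ are then distinct. Apply (U2) and replace the superscripts by rationals $t$. We get a $\C$-structure with points
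\[x(s),\qquad a_h(s,t)\quad(1\leq h\leq \ell),\qquad z(t)\qquad (s,t\in\QQ).\]
The value of a pair depends only on the letters $x,a_h,z$ of its two points, on the comparison of their $s$-coordinates and on that of their $t$-coordinates, when these exist.

Discard the points $a_h(s,t)$ with $|s-t|\geq1$. Let the \emph{height} of $x(s)$ and $a_h(s,t)$ be $s$, and let that of $z(t)$ be $t$. If the height of $v$ exceeds that of $u$ by at least $2$, every coordinate of $v$ exceeds every coordinate of $u$. So $\tau(u,v)$ is then a function $F$ of the two letters. This defines an $(\ell+2)$-rule whose arcs increase the height by less than $2$.

Let $|s-t|<1$. Since $x$ and $a_1^n$ are linked, one of their three values differs from $F(x,a_1)$. So there is an arc from $x(s)$ to some $a_1(s',t)$, where $s'$ is as close to $s$ as we wish, and possibly equal to it. We continue in this way along the path, and then use \eqref{eq:z}. We reach a point $z(t')$ with $t'$ as close to $t$ as we wish. Symmetrically, from $z(t)$ we reach a point $x(s')$ with $s'$ as close to $s$ as we wish.

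Alternating these two moves and gaining about $1/2$ each time, we reach arbitrarily large heights from $x(0)$. This is impossible since $\C$ has short paths.
\end{proof}

For the rest of the section we also suppose that no infinite band is a $\C$-structure. By (U2), an induced path of a link graph yields a band. Hence the components of a link graph have finite diameter. By Lemma \ref{lem:ball}, each of them has finitely many types over $M$.

\begin{lemma}\label{lem:cut}
Let $S$ be an infinite subset of a $\C$-structure $M$. Some ultrapower $M^{\U}$ has a partition of finite complexity with infinitely many points of $S^{\U}$ on each side.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be a nonprincipal ultrafilter on $S$. Let $I$ be the set of injective sequences $\NN\to S$, and let $x_n:I\to S$ be the $n$-th coordinate. The sets $x_n^{-1}(A)$, for $n\in\NN$ and $A\in\mathcal P$, lie in a common ultrafilter $\U$. The $x_n$ are distinct elements of $S^{\U}\setminus M$. Let $X$ be the union of their components in the link graph.

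We claim that $X$ has finitely many types over $M$. Otherwise choose $b_0,b_1,\dots$ with distinct types, where $b_k$ is in the component of $x_{n(k)}$. Let $I'$ be the set of sequences $(i_k)\in I^{\NN}$ such that $x_{n(k)}(i_k)$ does not depend on $k$. Let $\pi_k:I'\to I$ be the projections. Each $x_n$ is onto and maps members of $\U$ to members of $\mathcal P$. So the sets $\pi_k^{-1}(U)$, for $k\in\NN$ and $U\in\U$, lie in a common ultrafilter $\U'$. Composition with $\pi_k$ embeds $M^{\U}$ into $M^{\U'}$ and preserves links and types over $M$. The element $x_{n(k)}\circ\pi_k$ does not depend on $k$, and its component contains all the $b_k\circ\pi_k$. This component has infinitely many types, a contradiction.

If $a\in X$ and $b\notin X$, then $\tau(a,b)=\tau_>(a,b)$. By (U1), the set $X$ has finitely many types over its complement. This complement contains $S$.
\end{proof}

\subsection{Bounded width}

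\begin{lemma}\label{lem:split}
There is an integer $m$ such that, for every $R\in\C$ and every set $S$ of $m$ points of $R$, some partition $(X,Y)$ of $R$ has complexity less than both $|S\cap X|$ and $|S\cap Y|$.
\end{lemma}

\begin{proof}
Suppose that $(R_m,S_m)$ is a counterexample for each $m$. Apply Lemma \ref{lem:cut} to a nonprincipal ultraproduct $(M,S)$ of these pairs, and let $(X,Y)$ be the resulting partition of $M^{\U}$. Let $W$ be a finite set containing, for each side, a representative of each type over the other side.

Colour each point by its type over $W$, using $k:=|\Lambda|^{|W|}$ colours. Points of one side with the same colour have the same type over the other side. So there is a map $F$ such that no arc goes from $X$ to $Y$.

With $F$ fixed, $(M^{\U},S^{\U})$ satisfies the following first-order sentence. There are a tuple of $|W|$ points and two disjoint sets $X_0,Y_0$, each of $k+1$ points of the distinguished subset, such that the rule given by the tuple and $F$ has no directed path of length at most $d(k)$ from $X_0$ to $Y_0$.

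By \L o\'s's theorem the sentence holds in some $(R_m,S_m)$. There, the set of points reachable from $X_0$ is disjoint from $Y_0$. No arc leaves this set, so with its complement it forms a partition of complexity at most $k$. This contradicts the choice of $(R_m,S_m)$.
\end{proof}

The passage to a decomposition is the usual one for width parameters (compare \cite{OS}).

\begin{lemma}\label{lem:width}
The members of $\C$ have width at most $|\Lambda|^m$.
\end{lemma}

\begin{proof}
Let $R\in\C$ have domain $V$, and let $S\subsetneq V$ with $|S|\leq m$. We prove that $V\setminus S$ has a decomposition in which each node $Z$ has at most $|\Lambda|^m$ types over $V\setminus Z$. The lemma is the case $S=\emptyset$. The root and the singletons always satisfy the bound, so suppose $|V\setminus S|\geq2$. We use induction on $|V|+|V\setminus S|$.

If $|S|<m$, choose $v\notin S$ and apply the induction hypothesis to $S\cup\{v\}$. Join the resulting tree and $\{v\}$ under a new root.

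If $|S|=m$, take $(X,Y)$ from Lemma \ref{lem:split}. Let $Y_0\subseteq Y$ contain one point of each type over $X$. Then $|Y_0|<|S\cap Y|$. If $X\setminus S$ is nonempty, the induction hypothesis applies to $R_{\restriction X\cup Y_0}$ and $(S\cap X)\cup Y_0$, and gives a decomposition of $X\setminus S$. A subset $Z$ of $X$ has as many types over $V\setminus Z$ as over $(X\cup Y_0)\setminus Z$, so this decomposition satisfies the bound in $R$. Treat $Y\setminus S$ in the same way, and join the two trees if both exist.
\end{proof}

\subsection{Adding labels}
We describe structures by recolouring expressions, as in \cite{DRT}. The idea of cutting an expression along a long repetition of an idempotent comes from \cite{DL}. We combine it with a minimal bad sequence.

Fix a w.q.o. $Q$ and a set $\Gamma$ of $2|\Lambda|^m$ colours. A \emph{piece} is a member of $\C$, possibly empty, with a colouring $c$ in $\Gamma$ and a labelling in $Q$. Embeddings of pieces preserve colours and do not decrease labels. A class of pieces is \emph{admissible} if it is w.q.o. and closed under restriction.

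For $h:\Gamma\to\Gamma$, the \emph{recolouring} $hP$ is obtained by applying $h$ to the colours of $P$. For $F:\Gamma^2\to\Lambda$, let $P\oplus_FP'$ be the piece, if there is one, which is partitioned into $P$ and $P'$ and satisfies $\tau(x,y)=F(c(x),c(y))$ for $x\in P$ and $y\in P'$. These operations are order preserving, and there are finitely many of them.

An \emph{expression over} a class $\A$ of pieces is a finite rooted binary tree with a piece $P_t$ at each node $t$. The pieces at the leaves belong to $\A$. Each internal node $t$, with children $t'$ and $t''$, carries maps $h_t$ and $F_t$ such that $P_t=h_t(P_{t'}\oplus_{F_t}P_{t''})$. The \emph{result} of the expression is the piece at the root.

A \emph{segment} is a downward path $t_1,\dots,t_n$ of internal nodes, with $n\geq1$. Its \emph{map} is $h_{t_1}\circ\dots\circ h_{t_n}$, and its \emph{rank} is the size of the image of this map. Let $E_j(\A)$ be the class of results of the expressions over $\A$ all of whose segments have rank at least $j$.

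Take a decomposition given by Lemma \ref{lem:width}. Colour each node according to types over its complement, using disjoint sets of colours for two siblings. This gives an expression. So every $Q$-labelled member of $\C$, suitably coloured, belongs to $E_1(\A_0)$, where $\A_0$ is the admissible class of pieces with at most one point. Theorem \ref{thm:criterion} thus follows from the next lemma.

\begin{lemma}
If $\A$ is admissible, then $E_j(\A)$ is admissible for $1\leq j\leq|\Gamma|+1$.
\end{lemma}

\begin{proof}
Closure under restriction is obtained by restricting the leaves. We prove the w.q.o. property by downward induction on $j$. We have $E_{|\Gamma|+1}(\A)=\A$. Suppose that the lemma holds for $j+1$ and all admissible classes. Call a segment of rank at most $j$ a \emph{drop}. Let $D_n(\A)$ be the class of results of the expressions over $\A$ in which no branch contains more than $n$ disjoint drops.

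\begin{claim}\label{claim:drops}
If $\A$ is admissible, so is $D_n(\A)$.
\end{claim}

\noindent{\bf Proof of Claim \ref{claim:drops}.}
We have $D_0(\A)=E_{j+1}(\A)$. Let $n>0$. Let $\A_n$ consist of $\A$ and of the pieces $h(P\oplus_FP')$ with $P,P'\in D_{n-1}(\A)$. By induction on $n$, it is admissible. In an expression for a member of $D_n(\A)$, consider the highest nodes $t$ such that the segment from the root to $t$ is a drop. Their pieces belong to $\A_n$. Turning these nodes into leaves shows that $D_n(\A)\subseteq E_{j+1}(\A_n)$. \hfill$\Box$

\medskip
Suppose that $E_j(\A)$ is not w.q.o., and take a bad sequence in it such that the proper restrictions of its terms form a w.q.o. Let $\A'$ be the class of all recolourings of these proper restrictions and of the members of $\A$. It is admissible.

Let $P$ be a term of the sequence. Among the expressions over $\A'$ with result $P$ and with all ranks at least $j$, choose one with the fewest nodes. No child of the root has an empty piece. Otherwise we could delete the root and the subtree of this child, and absorb the map of the root into the other child.

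\begin{claim}\label{claim:few}
The number of disjoint drops on a branch of this expression is bounded by an integer $N$ independent of $P$.
\end{claim}

\noindent{\bf Proof of Claim \ref{claim:few}.}
Put $k:=|\Gamma|\,|\Lambda|^{|\Gamma|}$ and $n:=d(k)+1\geq2$. Suppose that a branch has very many disjoint drops, and apply Ramsey's theorem to their top nodes. We get internal nodes $t_0,\dots,t_n$, listed downwards, and a map $e$ of rank at most $j$, such that for all $a<b$ the segment from $t_a$ to the parent of $t_b$ has map $e$. In particular $e\circ e=e$.

For $i<n$, let $V_i$ be the set of points of $P_{t_i}$ which are not in $P_{t_{i+1}}$. Let $V_n$ be the domain of $P_{t_n}$. For $y\in V_i$, let $\gamma(y)$ be the colour of $y$ in $P_{t_i}$. For $x\in V_i$ with $i<n$, the operations of the expression determine a map $\delta_x:\Gamma\to\Lambda$ with the following property: whatever piece is placed at $t_{i+1}$, a point $y$ of colour $\alpha$ in it satisfies $\tau(x,y)=\delta_x(\alpha)$. For $x\in V_n$ choose $\delta_x$ arbitrarily. If $x\in V_i$ and $y\in V_{i'}$ with $i'\geq i+2$, then
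\begin{equation}\label{eq:far}
\tau(x,y)=\delta_x(e(\gamma(y))).
\end{equation}

Give each point $x$ of $P_{t_0}$ the colour $(\gamma(x),\delta_x)$. The right-hand side of \eqref{eq:far} defines a $k$-rule, and its arcs increase the index $i$ by at most one. Let $X$ be the set of points reachable from $V_0$, and let $Y$ be the rest of $P_{t_0}$. Then $V_0\subseteq X$, and $V_n\subseteq Y$ since $n>d(k)$. Moreover \eqref{eq:far} holds for all $x\in X$ and $y\in Y$.

Modify the expression as follows. Delete the points of $Y$ from the leaves which are not below $t_n$. Replace the subtree of $t_n$ by a single leaf carrying the labelled structure induced on $Y$, coloured by $e\circ\gamma$.

The piece at $t_0$ does not change. Values within $X$ and within $Y$ are the same as before. A point $y\in Y$ now has colour $e(\gamma(y))$ at each $t_i$, so the values between $X$ and $Y$ are the same by \eqref{eq:far}. Finally $e(\gamma(y))$ was already the colour of $y$ at $t_0$, because $y\notin V_0$.

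The new leaf belongs to $\A'$. Indeed, let $g$ be the map of the segment from the root to the parent of $t_0$, or the identity if $t_0$ is the root. The rank of $g\circ e$ is at least $j$, so $g$ is injective on the image of $e$. The colour of $y\in Y$ in $P$ is $g(e(\gamma(y)))$. Hence the new leaf is a recolouring of $P_{\restriction Y}$. This restriction is proper, since $Y$ misses the child of the root which is not on our branch.

Every segment of the new expression is a segment of the old one, and the new expression has fewer nodes. This is a contradiction. \hfill$\Box$

\medskip
By Claim \ref{claim:few}, the bad sequence lies in $D_N(\A')$. This contradicts Claim \ref{claim:drops}.
\end{proof}

\section{A proof of Theorem \ref{thm:main}}\label{sec:main}

$(i)\Rightarrow(ii)$ is trivial.

$(ii)\Rightarrow(iii)$. Take a sequence of members of $\C$ with two constants. We may suppose that the constants are always equal or always distinct. Give one label to the constants and the other label to the remaining points. Some three terms embed successively with their labels. If both embeddings exchange the constants, their composite preserves them. So the sequence is not bad.

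$(iii)\Rightarrow(i)$. We check the two hypotheses of Theorem \ref{thm:criterion}.

Suppose that $\C$ does not have short paths, and take $R_\mu$ from Lemma \ref{lem:word}. Let $\mathcal D_n$ be the class of structures isomorphic to some $({R_\mu}_{\restriction J},x,y)$, where $J$ is finite, $x,y\in J$ and $|x-y|\geq n$. These classes form a decreasing sequence of initial segments of a w.q.o. So there is $K$ such that $\mathcal D_n=\mathcal D_K$ for all $n\geq K$. By Lemma \ref{lem:rigid} there is a rigid interval $[x,y]$ with $y-x\geq K$. If $(J,D)$ is a witness for it, then $({R_\mu}_{\restriction J},x,y)$ belongs to $\mathcal D_K$ and to no $\mathcal D_n$ with $n>D$. This contradiction shows that $\C$ has short paths.

Suppose next that some infinite band is a $\C$-structure. Let $p\neq q$ be two columns and put
\[\Delta(p,q):=\{j\geq\max(p,q)+2: H(p,j)\neq H(q,j)\}.\]
Let $i<j$ be consecutive elements of $\Delta(p,q)$. Among the points of the columns $i,\dots,j$, those which separate $(p,0)$ and $(q,0)$ are exactly the points of the two end columns.

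To a member $(R,u,v)$ of $\C$ with two constants, associate the structure obtained by deleting $u$ and $v$ and marking the points which separate them. This operation is order preserving, so its image is w.q.o. The image contains the age of each marked band on columns $i,\dots,j$ as above. By Lemma \ref{lem:marked}, there is an integer $g$ such that $j-i\leq g$ for all choices of $p,q,i,j$.

If $p$ and $q$ are not asymptotic, $\Delta(p,q)$ is infinite, so it meets every sufficiently remote interval of $g$ integers. Given finitely many pairwise nonasymptotic columns, a single such interval therefore distinguishes them all. Hence there are at most $|\Lambda|^g$ classes of asymptotic columns. This contradicts Lemma \ref{lem:asymptotic}.

By Theorem \ref{thm:criterion}, $\C$ is hereditarily w.q.o. and has bounded width. This proves Theorem \ref{thm:main}. Corollary \ref{cor:main} follows, with the theorem of \cite{pouzet72} on bounds. \hfill$\Box$

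\section{A proof of Theorem \ref{thm:bichains}}\label{sec:bichains}

$(i)\Rightarrow(ii)$ is proved in \cite{BV}: delete the extra point and label each remaining point by its position relative to it.

$(ii)\Rightarrow(iii)$. The class of all finite bichains is not w.q.o., so some finite bichain $A$ is not in $\C$. Given $(B,I_1,I_2)$, insert a copy of $A$ between $I_h$ and its complement in each order $<_h$. Let $Z$ be a minimal subset of this copy such that $\widehat B:=B\cup Z$ is not in $\C$. Then $Z$ is nonempty and is included in
\[\kappa(\widehat B):=\{z\in\widehat B:\widehat B\setminus\{z\}\in\C\}.\]
In particular $\widehat B\in\C^{+1}$.

Given a sequence of such triples, we may pass to a subsequence and identify points so that $\widehat B_0\subseteq\widehat B_1\subseteq\cdots$. Since $\widehat B_0\notin\C$, we have $\kappa(\widehat B_n)\subseteq\widehat B_0$ for every $n$. So $Z_n=Z_m$ for some $n<m$. The inclusion then embeds the $n$-th triple into the $m$-th.

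For $(iii)\Rightarrow(i)$ we check again the hypotheses of Theorem \ref{thm:criterion}.

\subsection{Short paths}
Suppose that $\C$ does not have short paths. Take $R_\mu$ from Lemma \ref{lem:word}, and let $\Gamma$ be the set of colours which occur in it. The way two integers at distance at least $2$ compare in $<_h$ depends only on their colours and on which of them comes first in $\ZZ$. Write $\beta\prec_h\beta'$ if $i<_hj$ whenever $c(i)=\beta$, $c(j)=\beta'$ and $|i-j|\geq2$. Since each colour occurs infinitely often, $\prec_h$ is a strict order on $\Gamma$.

Fix $\alpha\in\Gamma$. Property $(iii)$ is unaffected by reversing either order. So we may suppose that two points of colour $\alpha$ at distance at least $2$ are ordered by $<_1$ and $<_2$ as in $\ZZ$. Call a colour $\beta$, and the points of that colour, \emph{neutral} if neither $\alpha\prec_h\beta$ nor $\beta\prec_h\alpha$ holds, for $h=1,2$. Then:

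\begin{itemize}
\item[$(*)$] a point of colour $\alpha$ and a neutral point at distance at least $2$ are ordered by $<_1$ and $<_2$ as in $\ZZ$.
\end{itemize}

Indeed, for a given neutral colour, $<_h$ either agrees with the order of $\ZZ$ on all such pairs or reverses it on all of them. The second case is excluded by considering a point of this colour between two distant points of colour $\alpha$.

\begin{claim}\label{claim:neutral}
There is $L$ such that every embedding into $R_\mu$ of an interval with $L$ elements sends some point of colour $\alpha$ to a neutral point.
\end{claim}

\noindent{\bf Proof of Claim \ref{claim:neutral}.}
By Lemma \ref{lem:rigid} and uniform recurrence, there is a rigid interval $W$ containing a point $p_\beta$ of each colour $\beta$. Let $(J,D)$ be a witness for $W$, and let $f$ be an embedding of an interval with $L$ elements. If $L$ is large, this interval contains as many translates $J+t$ as we wish, carrying the same word as $J$ and pairwise at distance at least $2$. The sets $f(W+t)$ are disjoint and have diameter at most $D$.

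Put $\psi_t(\beta):=c(f(p_\beta+t))$. For $L$ large enough, independently of $f$, there are $t,t'$ with
\[\psi_t=\psi_{t'}=:\psi\quad\text{and}\quad \max f(W+t)+2\leq\min f(W+t').\]
If $\beta\prec_h\beta'$, then $p_\beta+t<_hp_{\beta'}+t'$ and $p_\beta+t'<_hp_{\beta'}+t$. Applying $f$ to both inequalities gives $\psi(\beta)\prec_h\psi(\beta')$. If $\psi(\alpha)$ were not neutral, the iterates $\psi^n(\alpha)$ would form an infinite chain for $\prec_1$ or $\prec_2$. So $f(p_\alpha+t)$ is neutral. \hfill$\Box$

\medskip
Put $I_h(x):=\{i\in\ZZ:i\leq_hx\}$. Let $\mathcal D_n$ be the union of the ages of the structures $(R_\mu,I_1(x),I_2(y))$, where $x$ and $y$ have colour $\alpha$ and $y-x\geq n$. By $(iii)$, this decreasing sequence is constant from some $K$ on.

Choose a rigid interval $Y$, with witness $(J,D)$, so long that it contains points $x,y$ of colour $\alpha$ with $y-x\geq K$, and also $L+1$ integers before $x$ and $L+1$ integers after $y$. There are points $x',y'$ of colour $\alpha$ with $y'-x'>D+2$, and an embedding $f$ of $(R_\mu,I_1(x),I_2(y))_{\restriction J}$ into $(R_\mu,I_1(x'),I_2(y'))$.

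By Claim \ref{claim:neutral}, $Y$ contains points $p\leq x-2$ and $q\geq y+2$ of colour $\alpha$ whose images are neutral. We have $p\in I_1(x)$ and $q\notin I_2(y)$. Hence $f(p)\leq_1x'$ and $y'<_2f(q)$. By $(*)$, $f(p)\leq x'+1$ and $f(q)\geq y'-1$. So $f(Y)$ has diameter greater than $D$, a contradiction. Thus $\C$ has short paths.

\subsection{Bands}
Suppose that an infinite band $B$ is a $\C$-structure. Say that two distinct columns \emph{cross} in $<_h$ if neither lies entirely below the other. Two columns are linked if and only if they cross in one of the two orders.

Each column is monotone in $<_h$. If column $i$ is increasing and crosses column $j$, then $(i,s)<_h(j,t)<_h(i,s')$ whenever $s<t<s'$, and column $j$ is increasing too. The decreasing case is similar. It follows that two distinct columns which cross a third one in $<_h$ cross each other. Successive links of the band therefore alternate between the two orders.

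Exchanging the orders if necessary, we suppose that the pairs which cross in $<_1$ are the pairs $\{2n,2n+1\}$. Let $\Sigma_n$ be the union of these two columns. Of two such sets, one lies entirely below the other in $<_1$.

Call a pair $i<j$ \emph{exposed} if $\Sigma_i$ and $\Sigma_j$ lie below $\Sigma_l$ for all $l$ with $i<l<j$. In the band formed by the columns $2i+1,\dots,2j$, the two end columns then form an initial segment of $<_1$. By $(iii)$ and Lemma \ref{lem:marked}, there is $g$ such that $j-i\leq g$ for all exposed pairs.

There are integers $n_0<n_1<\cdots$ such that each pair $n_r<n_{r+1}$ is exposed and the sequence $(\Sigma_{n_r})$ is monotone. Indeed, if every set $\{\Sigma_l:l\geq n\}$ has a least member, let $\Sigma_{n_0}$ be the least of all, and let $\Sigma_{n_{r+1}}$ be the least with index greater than $n_r$. Otherwise, choose $n_0$ for which this set has no least member, and let $n_{r+1}$ be the first $l>n_r$ such that $\Sigma_l$ is below $\Sigma_{n_r}$. Call the columns $2n_r$ \emph{special}. Consecutive special columns are at distance at most $2g$.

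Let $\U$ be a nonprincipal ultrafilter on $\NN$. An element of $B^{\U}$ is \emph{escaping} if it is represented by a sequence whose column indices tend to infinity. For escaping $a,b$, the values $\tau_<(a,b)$ and $\tau_>(a,b)$ depend only on these indices.

If $a$ and $b$ are both represented in special columns, these two values differ, by monotonicity. So $a$ and $b$ are equal or linked. Moreover every escaping $a$ is linked to some $b$ such that $b_i$ lies in the column following that of $a_i$. It suffices to choose the row of $b_i$ so that $\tau(a_i,b_i)\neq\tau_<(a,b)$. After at most $2g$ such steps we reach an element represented in special columns. Thus all the escaping elements lie in one ball of the link graph.

By Lemma \ref{lem:ball}, which uses only short paths, they have finitely many types over $B$. Let $a^1,\dots,a^r$ represent these types. If the columns $p$ and $q$ are not asymptotic, some escaping element separates $(p,0)$ and $(q,0)$, and hence one of the $a^i$ does. So there are at most $|\Lambda|^r$ classes of asymptotic columns. This contradicts Lemma \ref{lem:asymptotic} and completes the proof of Theorem \ref{thm:bichains}. \hfill$\Box$

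\section{A proof of Theorem \ref{thm:one}}\label{sec:one}

\begin{lemma}\label{lem:hole}
Let $A$ be an open arc of length less than $1/2$. The age of $G_\theta\setminus A$ is hereditarily w.q.o.
\end{lemma}

\begin{proof}
For $x\notin A$, let $n(x)$ be the least positive integer such that $b(x):=x-n(x)\theta$ belongs to $A$. Since $\theta$ is irrational, $n(x)$ exists and is bounded. Partition the complement of $A$ into finitely many arcs, possibly reduced to points, of length less than $\theta/4$ and on which $n$ is constant. Let $P,P'$ be two of these arcs, and let $x\in P$ and $y\in P'$ be distinct.

If $P+\theta$ meets $P'$, then $n(y)=n(x)+1$, so $y-x-\theta=b(y)-b(x)$. Hence $x$ and $y$ are adjacent exactly when $b(y)$ strictly precedes $b(x)$ in $A$. The case where $P'+\theta$ meets $P$ is symmetric. In the remaining case the distance never equals $\theta$ on $P\times P'$, so adjacency does not depend on $x$ and $y$.

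A finite labelled induced subgraph is thus coded by a word. Its positions are the values of $b$, in increasing order. Each letter lists the arcs which contain a vertex with that value, with the labels of these vertices. Higman's theorem gives the result.
\end{proof}

\emph{One constant.} Consider a sequence of finite subsets $X_n$ of the circle, each with a constant. After rotation, the constant is $0$.

We may suppose that no two points of $X_0$ are at distance exactly $\theta$. To achieve this, let $\nu(x)$ be the largest integer such that $x,x-\theta,\dots,x-\nu(x)\theta$ all belong to $X_0$. Move each $x$ to $x+\varepsilon\nu(x)$ for a small $\varepsilon>0$, and rotate again. The graph does not change.

Now $(X_0,0)$ embeds into $(X,0)$ for every sufficiently dense set $X$ containing $0$. If it embeds into no later term, infinitely many $X_n$ avoid a common open arc, and Lemma \ref{lem:hole} applies. In both cases the sequence is not bad.

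\emph{The ages are distinct.} Since $\theta<1/3$, a finite clique lies in an arc of length less than $\theta$. Conversely an open arc of length $\theta$ is a clique. By averaging, any $N$ points contain a clique of size at least $\theta N$, while $N$ equally spaced points contain none of size greater than $\theta N+1$. So the age determines $\theta$. The assertion on bounds follows, since only countably many classes have finitely many bounds.

\emph{Clique-width.} Suppose that all members of $\age(G_\theta)$ have width at most $r$. Identify $N$ equally spaced points with $\ZZ/N\ZZ$, for $N$ large. Two of them are adjacent if their cyclic distance is at most $a:=\lfloor\theta N\rfloor$. A decomposition has a node $Z$ with $N/3\leq|Z|\leq2N/3$, and we may suppose that $Z$ has at most $r$ types over its complement.

Cut the cycle into $C$ arcs of at most $a$ points, with $C$ independent of $N$. In each arc, group the points of $Z$ by type. Let $[x,x']$ be the subarc spanned by a group. For $x<u\leq x'$, the vertex $u+a$ is adjacent to $x'$ and not to $x$, so it belongs to $Z$. Let $Z'\supseteq Z$ be the union of these subarcs, of which there are at most $Cr$. All but at most $Cr$ points of $Z'+a$ belong to $Z$. Hence
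\[N/3\leq|Z'|\leq 2N/3+Cr\quad\text{and}\quad|(Z'+a)\setminus Z'|\leq Cr.\]
Let $N$ tend to infinity along a subsequence on which the ends of the subarcs converge. We get a finite union of arcs, of measure between $1/3$ and $2/3$, which is invariant under rotation by $\theta$ up to a null set. This is impossible since $\theta$ is irrational. \hfill$\Box$

\section{Conclusion}

For hereditary classes of finite binary structures, all the notions of labelled well-quasi-order lying between two constants and arbitrary labels coincide. One constant gives a much weaker notion. Among the graphs associated to uniformly recurrent $0$-$1$ words it forces periodicity \cite{OPZ}, but by Theorem \ref{thm:one} it is compatible with irrational rotations.

We have not settled Problem 3 of \cite{PZ} for relations of higher arity. The proof in Section \ref{sec:main} rests on the fact that two points of a binary structure define a subset, the set of points which separate them. This has no direct counterpart for ternary relations.

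\begin{problem}
Does Theorem \ref{thm:main} hold for every finite relational signature?
\end{problem}

\begin{thebibliography}{99}

\bibitem{BL} S. Braunfeld and M. C. Laskowski, Characterizations of monadic NIP, \emph{Trans. Amer. Math. Soc. Ser. B} 8 (2021), 948--970.

\bibitem{brignall} R. Brignall, Hereditary pattern-free classes are not always 2-wqo, arXiv:2607.22921, 2026.

\bibitem{BC} R. Brignall and D. Cocks, A framework for minimal hereditary classes of graphs of unbounded clique-width, \emph{SIAM J. Discrete Math.} 37 (2023), 2558--2584.

\bibitem{BV} R. Brignall and V. Vatter, Labelled well-quasi-order for permutation classes, \emph{Combinatorial Theory} 2 (2022), no. 3; arXiv:2103.08243.

\bibitem{DRT} J. Daligault, M. Rao and S. Thomass\'e, Well-quasi-order of relabel functions, \emph{Order} 27 (2010), 301--315.

\bibitem{DL} M. Dumas and A. Lopez, Well-quasi-ordered classes of bounded clique-width, \emph{LICS 2026}, LIPIcs 380, 38:1--38:24; arXiv:2601.18571.

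\bibitem{DMT} J. Duron, N. M\"ahlmann and S. Toru\'nczyk, Hereditary 2-WQO graph classes have bounded clique-width, arXiv:2607.10939, 2026.

\bibitem{higman} G. Higman, Ordering by divisibility in abstract algebras, \emph{Proc. London Math. Soc.} (3) 2 (1952), 326--336.

\bibitem{LRZ} V. Lozin, I. Razgon and V. Zamaraev, Well-quasi-ordering versus clique-width, \emph{J. Combin. Theory Ser. B} 130 (2018), 1--18.

\bibitem{NW} C. St. J. A. Nash-Williams, On well-quasi-ordering finite trees, \emph{Proc. Cambridge Philos. Soc.} 59 (1963), 833--835.

\bibitem{OPZ} D. Oudrar, M. Pouzet and I. Zaguia, Minimal prime ages, words and permutation graphs, arXiv:2206.01557, 2022.

\bibitem{OS} S. Oum and P. Seymour, Approximating clique-width and branch-width, \emph{J. Combin. Theory Ser. B} 96 (2006), 514--528.

\bibitem{pouzet72} M. Pouzet, Un bel ordre d'abritement et ses rapports avec les bornes d'une multirelation, \emph{C. R. Acad. Sci. Paris S\'er. A-B} 274 (1972), A1677--A1680.

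\bibitem{PZ} M. Pouzet and I. Zaguia, Hereditary classes of ordered sets of width at most two, \emph{European J. Combin.} (2024), article 103813; arXiv:2112.02633.

\end{thebibliography}

\end{document}
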